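\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,booktabs}
\usepackage[margin=2.2cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\setenumerate[1]{label=(\roman*),font=\normalfont}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bB}{\mathbb B}
\newcommand{\bN}{\mathbf N}
\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Scale}{Scale}
\DeclareMathOperator{\capa}{Cap}
\DeclareMathOperator{\len}{len}

\begin{document}
\title{The scaling limit of the wired minimal spanning forest\\ in high dimensions and on nonamenable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the tree of the origin in the wired minimal spanning forest of $\Z^d$, $d\ge 11$, has a scaling limit in the local Gromov--Hausdorff--Prokhorov topology. The limit is the continuum tree $\cM^\infty$ that Angel and S\'enizergues obtained from the Poisson-weighted infinite tree. The theorem holds on every Cayley graph whose critical percolation pentagon diagram is finite. By a recent result on the critical two-point function, this includes all nonamenable Cayley graphs.
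\end{abstract}

\section{Introduction}

Give i.i.d.\ continuous weights to the edges of an infinite, connected, locally finite graph $G$. The \emph{wired minimal spanning forest} (WMSF) $F$ consists of the edges that are not the heaviest edge of any cycle or two-way infinite path. It is the limit of the minimal spanning trees (MST) of finite pieces of $G$ with wired boundary, and its law does not depend on the weight distribution \cite{LPS}. We determine the large-scale intrinsic geometry of its trees in the mean-field regime.

\paragraph{The mean-field trees.}
Write $\Scale(a,b;X)$ for the measured metric space $X$ with distances multiplied by $a$ and masses by $b$. The MST of the complete graph has a compact scaling limit \cite{ABGM}, which it shares with the MST of the random $3$-regular graph \cite{ABS}. Its local limit is the root component $\mathrm M^\infty$ of the WMSF of the Poisson-weighted infinite tree (PWIT), studied in \cite{AB,NT}. Angel and S\'enizergues built a non-compact tree $\cM^\infty$, of Hausdorff dimension $3$, by aggregating Brownian trees, and proved the following.

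\begin{theorem}[\cite{AS}]
There is a constant $C_0$ such that $\Scale(r,r^3/C_0;\mathrm M^\infty)\to\cM^\infty$ in distribution as $r\to0$, in the local Gromov--Hausdorff--Prokhorov (GHP) topology.
\end{theorem}

\paragraph{Lattices and groups.}
These limits are expected to be universal. The proof in \cite{AS}, however, uses the exact branching structure of the PWIT, and much less is known on graphs with cycles. Bai, Gu and Peres \cite{BGP} recently showed that the WMSF of $\Z^d$, $d\ge11$, has infinitely many trees, and found the order of its two-point function. Blanc-Renaudie and Hutchcroft \cite{BH} obtained the scaling limit of \emph{critical} clusters in high dimensions. On nonamenable graphs, Hutchcroft \cite{Hsuper} found the tails of slightly supercritical finite clusters under an $L^2$ condition. To our knowledge, no scaling limit was known for the intrinsic geometry of the WMSF on any of these graphs.

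\paragraph{Towards universality.}
A ball of radius $r$ in $F$ is assembled at percolation parameters within $1/r$ of $p_c$. But the part assembled there has only about $r^2$ of its $r^3$ vertices. The others arrive at all later parameters, up to $p=1$. A Brownian limit for near-critical clusters therefore does not determine the limiting measure, and small errors made at each of the $\log r$ later scales could add up. Our proof avoids summing over these scales.

\subsection{Structure of the forest}

From now on $G$ is an infinite Cayley graph with identity $o$ and degree $D$. We use exponential weights of mean one and subtract $-\log(1-p_c)$ from each, obtaining the \emph{labels}. An edge is \emph{$u$-open} if its label is at most $u$, so that level $u=0$ is critical. Let $K_u(x)$ be the $u$-open cluster of $x$, let $K_u=K_u(o)$, and let $\cC_u$ be the union of the infinite $u$-clusters. Put
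\[
\theta(u)=\P(o\in\cC_u),\qquad \chi(a)=\E|K_{-a}|,\qquad \tau(x,y)=\P(y\in K_0(x)).
\]
Viewing $\tau$ as a matrix, we assume the \emph{pentagon condition}
\begin{equation}\label{pentagon}
\tau^5(o,o)<\infty .
\end{equation}
It implies the triangle condition, hence $\theta(0)=0$, hence that all trees of $F$ are one-ended \cite{LPS}. The ray of $F$ starting at $x$ is the \emph{future} of $x$. We write $\mathsf T$ for the tree of $o$, with its graph distance $d$ and counting measure. On a finite cluster, $d$ denotes the distance in its MST.

\paragraph{Invasion, ponds and cells.}
The \emph{invasion} from $x$ repeatedly adds the edge of least label leading to a new vertex. It stays in $F$ and contains the future of $x$ \cite{LPS}. For $\delta>0$ it enters $\cC_\delta$ (see Proposition~\ref{invasion}), and afterwards crosses only $\delta$-open edges. It enters at $\pi_\delta(x)$, the first vertex of the future of $x$ in $\cC_\delta$. The set invaded earlier is the \emph{history} of $x$ at level $\delta$. All edges leaving the history have labels above $\delta$.

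The invasion therefore crosses a largest label $u>0$. The set invaded before this is the \emph{pond} of $x$, the number $u$ is its \emph{level}, and the edge crossed is its \emph{outlet}. The pond is the cluster of $x$ for the labels below $u$, and $F$ restricts on it to its MST. The future of $x$ runs through ponds of decreasing levels.

The \emph{cells} at level $\delta$ are the components of $F\setminus\cC_\delta$. Each is a finite union of ponds, joined to $\cC_\delta$ by exactly one edge of $F$. We write $\Gamma_\delta(x)$ for the cell of $x$, which is empty if $x\in\cC_\delta$.

\subsection{Summary of the results}

The normalization comes from the subcritical phase. For $\eps>0$ let
\[
m=m_\eps=\frac{\E|K_{-\eps}|^2}{\chi(\eps)},\qquad
h=h_\eps=\frac{1}{\chi(\eps)}\,\E\sum_{x\in K_{-\eps}}d(o,x),\qquad
\beta=\beta_\eps=\frac{\chi(\eps)}{m_\eps}.
\]
These have orders $\eps^{-2}$, $\eps^{-1}$ and $\eps$ respectively.

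\begin{theorem}\label{main}
Let $G$ be a Cayley graph satisfying \eqref{pentagon}. Then
\[
\Scale\Big(\frac1{h_\eps},\frac{2\beta_\eps}{m_\eps};\mathsf T\Big)\xrightarrow[\eps\to0]{}\cM^\infty
\]
in distribution, in the local GHP topology of \cite{ADH}. In particular there is a function $b(r)\asymp r^3$ such that $\Scale(r,b(r);\mathsf T)\to\cM^\infty$ as $r\to0$.
\end{theorem}

The second statement follows from the first because $\Scale(a,a^3;\cM^\infty)$ has the law of $\cM^\infty$. We do not prove that $b(r)/r^3$ converges.

\begin{corollary}
The conclusion of Theorem~\ref{main} holds on $\Z^d$ for every $d\ge11$, and on every Cayley graph of a finitely generated nonamenable group.
\end{corollary}

\begin{proof}
For $d\ge11$ we have $\tau(0,x)\le C(1+|x|)^{2-d}$ \cite{FH}, which gives \eqref{pentagon} because $d>10$. Condition \eqref{pentagon} also holds whenever $\tau$ is a bounded operator on $\ell^2$. This was proved for nonamenable hyperbolic graphs in \cite{Hhyp}, and for all nonamenable quasi-transitive graphs in the preprint \cite{OAI}, which we use only here.
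\end{proof}

\paragraph{The method.}
The main tool is Proposition~\ref{obstacles}. It says that deleting an \emph{arbitrary} set of $O(\eps^{-2})$ vertices around a point of a large cluster changes the macroscopic law of the cluster only by a scalar factor. Since the set is arbitrary, it can be the whole history of an invasion. The scalar is then determined by the fact that probabilities sum to one, and the later scales never have to be analysed precisely.

Several ideas are borrowed. The decomposition into ponds follows \cite{AB,AS}. Identifying a limit by differential equations for its moments follows \cite{Hlong}. Lemma~\ref{averages} combines the separation argument of \cite{AN} with the principle of indistinguishability of \cite{LS}. Lemma~\ref{escape} uses the differential inequality of \cite{DT} and sprinkling as in \cite{DERST}. On $\Z^d$, capacity and subsets of linear energy were already used to control invasion in \cite{BGP}.

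\subsection{Organization of this paper}

Section~\ref{sec:tools} states the percolation estimates, whose proofs are in Appendices~\ref{app:A} and~\ref{app:B}. Section~\ref{sec:limit} describes $\cM^\infty$ in the form that we need. Section~\ref{sec:proof} proves Theorem~\ref{main}.

\section{Estimates and obstacles}\label{sec:tools}

\subsection{Reminder about mean-field percolation}

Constants $c,C$, and those implicit in $\lesssim$, depend on $G$ and on parameters declared fixed. Levels lie in a small fixed interval $[-\delta_0,\delta_0]$. Paths are self-avoiding. Two sets \emph{touch} if their distance in $G$ is at most one, and an edge touches a set if it has an endpoint there. An \emph{$a$-block} is a $(-a)$-cluster. We write $K^A_u$ for the cluster of $o$ in $G\setminus A$, and $\bB_u(x,r)$ for the set reached from $x$ by $u$-open paths of length at most $r$.

We use the mass-transport principle and the BK inequality freely, the latter also for edge-disjoint paths that are open at different levels. The triangle condition gives (see \cite{AN,BA,Htri} and \cite[Lemma~2.1]{Hsuper})
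\begin{equation}\label{basic}
\chi(a)\asymp a^{-1},\qquad \E|K_{-a}|^k\le(2k-3)!!\,\chi(a)^{2k-1},\qquad \P(|K_u|\ge n)\lesssim n^{-1/2}+u_+ .
\end{equation}

\paragraph{Thinning.}
Suppose that an increasing event always has a witness of at most $\ell$ edges. Lowering the level by $a$ then costs at most a factor $e^{Ca\ell}$ in its probability. In particular
\begin{equation}\label{ball}
\E|\bB_u(o,r)|^k\lesssim_k r^{2k-1}e^{Ckru_+}.
\end{equation}

\paragraph{Long paths.}
Let $\sigma_\ell^u(x,y)$ be the probability that a $u$-open path of length at least $\ell$ joins $x$ to $y$. Cutting the path at $j$ of its vertices bounds this by $\binom{\ell}{j}^{-1}$ times the $(j+1)$-st power of the two-point matrix. The subcritical two-point matrices are positive semidefinite \cite{AN}, so all entries of $\tau^5$ are at most $\tau^5(o,o)$. Hence, for $i+j\le4$,
\begin{equation}\label{long}
\sup_{x,y}\,(\tau^i\sigma^0_\ell\tau^j)(x,y)\lesssim\ell^{\,i+j-4},\qquad \sum_y\sigma_\ell^{-a}(o,y)\lesssim a^{-1}e^{-ca\ell}.
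\end{equation}
Moving an argument of $\tau$ to a neighbour changes it by a bounded factor. The orders of $m$, $h$ and $\beta$ stated above follow from \eqref{basic}--\eqref{long}.

\subsection{A priori estimates}

Let $\len K_u$ be the length of the longest open path from $o$.

\begin{lemma}\label{paths}
We have $\P(\len K_u\ge\ell)\lesssim1/\ell$ when $u\lesssim1/\ell$. If $\ell\ge2/a$ and $|u|\le a$, then on every subgraph of $G$,
\[
\P(\len K_{-a}\ge\ell)\lesssim ae^{-ca\ell},\qquad \P(|K_u|\le n,\ \len K_u\ge\ell)\lesssim a\,e^{Ca^2n-ca\ell}.
\]
\end{lemma}

An invasion absorbs each $\delta$-block that it enters before doing anything else. Let $J_\delta(x)$ be the number of $\delta$-blocks entered by the invasion from $x$, up to and including the first one in $\cC_\delta$. Let $V_\delta(x)$ be the size of the history of $x$ at level $\delta$.

\begin{proposition}\label{invasion}
Let $y\ge1$.
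\begin{enumerate}
\item $\P(J_\delta(o)>y/\delta)+\P(V_\delta(o)>y\delta^{-2})\lesssim\exp(-cy^{1/5})$.
\item Given the $\delta$-block $B$ of $o$, with $|B|\le y^{1/10}\delta^{-2}$, the event $\{o\in\cC_{2\delta},\,J_\delta(o)>y/\delta\}$ has conditional probability $\lesssim\exp(-cy^{1/5})$.
\item Fix $L$. As $M\to\infty$, we have $\eps^{-1}\P(M\eps^{-2}\le|K_u^A|<\infty)\to0$, uniformly in small $\eps$, in $|u|\le L\eps$ and in $|A|\le L\eps^{-2}$.
\end{enumerate}
\end{proposition}

\begin{lemma}\label{descent}
For $M\ge1$ we have $\P\big(d(\pi_\delta(o),\pi_{\delta/M}(o))\le1/\delta\big)\lesssim M^{-1/2}$.
\end{lemma}

Let $\Delta_\delta(x)$ be the number of $x'$ with $d(\pi_\delta(x),\pi_\delta(x'))\le1/\delta$.

\begin{proposition}\label{volume}
The variables $\delta^3|\Gamma_\delta(o)|$ and $\delta^3\Delta_\delta(o)$ are tight as $\delta\to0$.
\end{proposition}

\begin{lemma}\label{clean}
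For small $\delta$ and large $\lambda$ there is an equivariant random set $Z(\delta,\lambda)$, containing $o$ with probability $\lesssim\delta^3\exp(-\lambda^c)$, with the following property. Let $\gamma$ be a $2\delta$-open path of $F$ such that no $\delta$-block met by $\gamma$ intersects $Z(\delta,\lambda)$.
\begin{enumerate}
\item If $\gamma$ has length at least $\lambda/\delta$, it meets a $\delta$-block of size at least $\delta^{-2}/\lambda$ and diameter at most $\lambda/\delta$.
\item If $\gamma$ is part of a future and lies in $\cC_{2\delta}\setminus\cC_\delta$, its length is $\lesssim\lambda^{11}/\delta$.
\end{enumerate}
\end{lemma}

\subsection{Obstacles}\label{sec:obst}

Fix $L$ and $j\ge1$, and let $|u|\le L\eps$. An \emph{obstacle} is a set $A\not\ni o$ with $|A|\le L\eps^{-2}$. The errors below are uniform in $u$ and in the obstacles as $\eps\to0$. Define
\[
\alpha(A)=\E|K^A_{-\eps}|/\chi(\eps),
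\]
with $\alpha(A)=0$ if $o\in A$. By the BK inequality,
\begin{equation}\label{lip}
|\alpha(A)-\alpha(A')|\le\sum_{z\in A\triangle A'}\tau(o,z).
\end{equation}
Let $R=(\log1/\eps)^{1/4}$, and call a cluster \emph{short} if it contains no open path of length $R/\eps$.

Given obstacles $A_0,\dots,A_j$ and a tuple $v=(v_0,\dots,v_j)$ with $v_0=o$, put $A(v)=\bigcup_i v_iA_i$ and $K^v=K_u^{A(v)}$. Let $\mathcal E_v$ be the event that $K^v$ is short and contains every $v_i$, and that no two of the sets $v_iA_i$ touch. A \emph{test function} $f(K,v)$ is a bounded Lipschitz function of $|K|/m$ and of the distances $d(v_i,v_{i'})/h$ that vanishes unless $|K|/m\in[1/L,L]$.

\begin{proposition}\label{obstacles}
The following hold uniformly over test functions with bounded Lipschitz norm.
\begin{enumerate}
\item $\displaystyle\sum_v\E[f(K^v,v);\mathcal E_v]=\prod_{i}\alpha(A_i)\sum_v\E[f(K_u,v);v\subset K_u]+o(\eps^{1-2j})$.
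\item There is $\kappa_\eps\in[0,D]$, depending only on $\eps$, with this property. If $A_0=\emptyset$ and we insert the weight $\sum_{z\sim o}\alpha\big(z^{-1}(K^v\cup A(v))\big)$ on the left of \emph{(i)}, the main term is multiplied by $\kappa_\eps$.
\item $\P(|K_u^A|=\infty)=\alpha(A)\theta(u)+o(\eps)$.
\end{enumerate}
\end{proposition}

\paragraph{Degenerate tuples.}
The following list is used both in the proof of this proposition and in Section~\ref{sec:proof}. Put
\[
\ell_1=\eps^{-0.8},\quad \ell_2=\eps^{-0.9},\quad \ell_3=\eps^{-0.99},\quad a_0=\eps^{0.92},\quad r=R^2/\eps .
\]
Make each vertex a \emph{ghost} independently with probability $\ell_2^{-2}$. In the list, paths are $u$-open and have length at most $r$, except that a path to a ghost may have any length. A tuple $v\subset\bB_u(o,r/2)$ is \emph{degenerate} if one of the following holds for some $i\ne i'$.
\begin{enumerate}[label=(D\arabic*)]
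\item A path of length at most $2\ell_3$ joins $v_i$ to $v_{i'}$.
\item A path of length at least $\ell_1$ joins $v_i$ to a vertex touching $v_iA_i$.
\item There are three edge-disjoint paths from some vertex. The first ends at $v_i$ and has length at most $\ell_1$, the second has length $\ell_3$, and the third has length $\ell_2/2$ or ends at a ghost.
\item A path of length $2\ell_3$ from $v_i$ has a label above $-a_0$ among its first $\ell_2$ edges.
\item The $\eps^{0.95}$-block of $v_i$ contains a $(-\eps^{0.95})$-open path of length $\eps^{-0.96}$.
\item The sets $v_iA_i$ and $v_{i'}A_{i'}$ touch, or $\sum_z\tau(v_i,z)>\eps^{1/2}$. Here $z$ runs over $v_{i'}A_{i'}$ and over the part of $\bB_u(v_i,r)$ outside the $a_0$-block of $v_i$.
\item A path of length at least $\ell_1$ with adjacent endpoints starts in $\bB_u(v_i,r)$.
\item A path from $v_i$ to $v_{i'}$ has two positive labels at most $\ell_1$ steps apart.
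\end{enumerate}

\begin{lemma}\label{degenerate}
The expected number of degenerate tuples is $o(\eps^{1-2j})$.
\end{lemma}

\section{The tree $\cM^\infty$}\label{sec:limit}

For $u\in\mathbb R$, let $\bN_u$ be the $\sigma$-finite law of a rooted Brownian tree $(T,\mu_T)$, in Aldous' normalization, whose mass $x$ has distribution
\[
(2\pi)^{-1/2}x^{-3/2}e^{-u^2x/2}\,dx .
\]
We call the root the \emph{outlet}. We rewrite the construction of \cite[Section~3]{AS} so that all links of the chain use the same clock.

Take a Poisson process of \emph{levels} on $(0,\infty)$ with intensity $du/u$. For each level $u$ take a \emph{seed} $(T,v)$ with law $u\,\bN_u(dT)\mu_T(dv)$, and call $v$ its entrance. Glue the outlet of each seed to the entrance of the next lower seed. At each time $u>0$, attach further trees by their outlets, with intensity $du\,\nu_{u-}(dz)\,\bN_u(dT)$, and give them level $u$. Here $\nu_u$ is the sum of the mass measures of all trees of level at most $u$. We call all these trees ponds. The completion of their union is $\cM^\infty$. It is rooted at the limit of the high seeds and carries the measure $\lim_{t\to\infty}\nu_t/t$.

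For $0<s<t$, let $\cM_{s,t}$ be the part grown up to time $t$ from the seeds with levels in $(s,t)$. It carries the measure $\nu_t$, has total mass $W_{s,t}$, and is rooted at the entrance $\rho$ of the highest of these seeds. With probability $s/t$ there is no such seed, and $\cM_{s,t}$ is a point of mass zero. Let $\cM_s$ be the part of $\cM^\infty$ grown from the seeds above level $s$.

By \cite[Section~3]{AS}, the mass grown from a seed of level $u$ by time $t$, divided by $t$, is a martingale in $t\geq u$. It has mean $u^{-3}$, a positive limit, and a supremum with exponential tails. The diameter of the part grown from this seed is $u^{-1}$ times a variable with all moments. Summing over seeds gives the following, for fixed $s$.
\begin{enumerate}[label=(M\arabic*)]
\item $\Scale(1,1/t;\cM_{s,t})\to\cM_s$ in probability for the GHP distance as $t\to\infty$. Every ball about the root of $\cM^\infty$ lies in $\cM_s$ for small enough $s$.
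\item $W_{s,t}$ has an exponential moment, $\E W_{s,t}^2\lesssim t^2$, and $W_{s,t}/t$ has a positive limit.
\end{enumerate}

Consider a tuple $(\rho,z_1,\dots,z_k)$ in $\cM_{s,t}$. Its \emph{blueprint} is the following rooted tree. The leaves are the $k+1$ points. The other vertices are the ponds met on the way from these points to the outlet of the lowest seed. The parent of a point is the pond containing it, and the parent of a pond is the pond to which it is glued.

\begin{lemma}\label{formula}
Restricted to a given blueprint, the expectation of $\nu_t^{\otimes k}$ is the measure
\[
\frac st\prod_{\text{ponds}}du\;\bN_u(dT)\;\mu_T^{\otimes j}(dv_1,\dots,dv_j).
\]
Here $j$ is the number of children of the pond and $v_1,\dots,v_j$ are their positions. The levels lie in $(s,t)$ and decrease from child to parent.
\end{lemma}

\begin{proof}
The seed levels in $(s,t)$ have density $(s/t)\prod du/u$. Each factor $1/u$ cancels against the law of the seed. The other ponds are handled by the Mecke formula, starting from the seeds.
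\end{proof}

\section{The root component and its scaling limit}\label{sec:proof}

\subsection{Outline of the proof of Theorem~\ref{main}}

We show that the cell $\Gamma_{\eps s}(o)$ converges to $\cM_s$. There are four steps.
\begin{enumerate}[label=(\alph*)]
\item Finite clusters at level $\eps u$ converge to $\bN_u$.
\item Conditionally on $o\in\cC_{\eps t}$, the part of the cell in $\cC_{\eps t}$ converges to $\cM_{s,t}$.
\item For large $t$, the counting measure on the cell is close to a multiple of its restriction to $\cC_{\eps t}$.
\item The cell has no long thin branches.
\end{enumerate}

\subsection{Convergence of finite clusters}

\begin{proposition}\label{clusters}
For $u\in\mathbb R$ and every test function $f$,
\[
\beta^{-1}m^{-j}\sum_v\E[f(K_{\eps u},v);v\subset K_{\eps u}]\to\int\bN_u(dT)\int f\,d\mu_T^{\otimes j}.
\]
Moreover $\theta(\eps u)/\beta\to2u_+$ and $\eps\kappa_\eps\chi(\eps)\to1$.
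\end{proposition}

\begin{proof}
Let $K=K_{\eps u}$, let $\lambda>0$, and let $P$ be a monomial in the distances between $k+1\ge2$ points, divided by $h$. Put
\[
f_P(u,\lambda)=\beta^{-1}m^{-k}\,\E\Big[e^{-\lambda|K|/m}\sum_{v_1,\dots,v_k\in K}P(o,v_1,\dots,v_k)\Big],\qquad
\Theta(u,\lambda)=\beta^{-1}\E\big[1-e^{-\lambda|K|/m}\big].
\]
Infinite clusters contribute zero to $f_P$. Write $f_k$ when $P=1$, so that $\partial_\lambda\Theta=f_1$. For $u<0$ we also allow $\lambda=0$.

By \eqref{basic} and Lemma~\ref{paths}, these functions are locally bounded, uniformly in $\eps$. By the same bounds and Proposition~\ref{invasion}(iii), finite clusters contribute little if their rescaled size is very small or very large, or if their rescaled diameter is very large. This remains true after an obstacle is deleted. So Proposition~\ref{obstacles} applies to these functionals.

\emph{The equations.} As $u$ grows, each closed edge opens at rate $\eps$. Suppose that an edge $yz$ joins the cluster of $o$, which contains $y$, to another cluster. Old tuples have their weight multiplied by $e^{-\lambda|K_{\eps u}(z)|/m}$, and new tuples appear with points on both sides. Re-root at $y$ and condition on its cluster, which is an obstacle for $z$. Apply Proposition~\ref{obstacles}(i) and (iii) to the cluster of $z$, and then (ii) to the cluster of $y$. With $\bar\kappa=\eps\kappa_\eps\chi(\eps)$, this gives, up to errors $o(1)$,
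\begin{equation}\label{ode}
\partial_u\Theta=\bar\kappa\,\Theta\,\partial_\lambda\Theta,\qquad
\partial_uf_P=\bar\kappa\,\Theta\,\partial_\lambda f_P+\bar\kappa\sum f_{P'}f_{P''}.
\end{equation}
The sum runs over the splittings of the points into two nonempty groups, and over the terms $P'P''$ obtained from $P$ by writing each distance between the groups as a distance to $y$ plus a distance to $z$.

By the Arzel\`a--Ascoli theorem there are subsequential limits, and they solve \eqref{ode} exactly. Poisson--Galton--Watson trees of mean $1+\eps u$ obey the same equations in the limit, with $\bar\kappa=1$, since the tree across a new edge is an independent copy. With $m=\eps^{-2}$, $h=\eps^{-1}$ and $\beta=\eps$ they converge to $\bN_u$ with all the moments above \cite{Ald,ADJ}, and their $\Theta$ tends to $u+\sqrt{u^2+2\lambda}$. We show that every subsequential limit equals this solution.

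\emph{Uniqueness for $u<0$.} Take $\lambda=0$, so that $\Theta=0$. Then $f_1'=\bar\kappa f_1^2$. Since $f_1\asymp1/|u|$ and $f_1(-1)=1$, we get $\bar\kappa=1$ and $f_1=1/|u|$. Any other $f_P$ solves
\[
f_P'=(k+1)f_P/|u|+\dots,
\]
where the omitted terms involve fewer points, or as many points and a lower degree. So two solutions that agree on those terms differ by a multiple of $|u|^{-k-1}$. By \eqref{basic} and Lemma~\ref{paths}, $f_P\lesssim|u|^{1-2k-\deg P}$. Letting $u\to-\infty$ shows that the multiple is zero when $k+\deg P>2$. The two remaining functions equal $1$ at $u=-1$, by the definitions of $m$ and $h$.

Thus all the moments are those of $\bN_u$. Masses and distances have exponential moments under the size-biased version of $\bN_u$, so the measures agree. This determines $f_P$ and $\Theta$ for all $u<0$ and $\lambda\ge0$.

\emph{Uniqueness for $u\ge0$.} Fix $u_1\ge0$ and $\lambda_1>0$, and put $\Theta_1=\Theta(u_1,\lambda_1)$. Along the line $\lambda(u)=\lambda_1+\Theta_1(u_1-u)$ we have $\frac{d}{du}\Theta=(\Theta-\Theta_1)f_1$, so $\Theta$ is constant there. Hence
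\[
\Theta_1=\Theta\big(-1,\lambda_1+\Theta_1(u_1+1)\big).
\]
The right side is concave in $\Theta_1$ and positive at zero, so this determines $\Theta_1$. Along the line, \eqref{ode} becomes the triangular system $\frac{d}{du}f_P=\sum f_{P'}f_{P''}$, with known data at $u=-1$. So every $f_P(u_1,\lambda_1)$ is determined, and the moments again determine the measure.

Finally, $\Theta(u,\lambda)-\theta(\eps u)/\beta\to0$ as $\lambda\to0$, uniformly in $\eps$, by \eqref{basic} and Proposition~\ref{invasion}(iii). This gives the limit of $\theta(\eps u)/\beta$.
\end{proof}

\subsection{Convergence of a cell at a finite level}

Fix $0<s<t$ and $L,y\ge1$. Put $\delta=\eps t$, $\Gamma=\Gamma_{\eps s}$ and $\P^\delta=\P(\,\cdot\mid o\in\cC_\delta)$.

A vertex of $\cC_\delta\setminus\cC_{\eps s}$ is \emph{regular} if its future meets at most $L$ ponds above level $\eps s$, and each of them is short and has size in $[m/L,Lm]$. Regular points of $\cM_{s,t}$ are defined likewise, with masses in $[1/L,L]$ and no condition of shortness. A vertex $x$ is \emph{admissible} if $J_\delta(x)\le y/\delta$ and $V_\delta(x)\le y\delta^{-2}$. Let $q=\P(o\text{ is admissible})$.

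We count tuples $(x_0,\dots,x_k)$ with $x_0=o$, in which each index is declared in advance to be \emph{plain} or a \emph{source}. A plain point must be regular, so its history at level $\delta$ is empty. A source $x$ must be admissible, with $\pi_\delta(x)$ regular. All the points must lie in one cell, and no two histories may touch.

\begin{proposition}\label{tuples}
Suppose that there are $n$ sources, and let $g$ be a bounded continuous function of a distance matrix. Summing over the tuples just described,
\[
\theta(\delta)^{n-1}m^{-k}\,\E\sum g\Big(\frac{d(\pi_\delta(x_i),\pi_\delta(x_{i'}))}{h}\Big)
=q^n\,\E\int g(\rho,z_1,\dots,z_k)\,\mathbf 1_{\{\text{all regular}\}}\,d\nu_t^{\otimes k}+o(1).
\]
\end{proposition}

\begin{proof}
\emph{Histories.} For a finite set $A$, let $\omega(A)$ be $\theta(\delta)$ times the expected number of $x$ with the following properties. The invasion from $x$ enters one of its first $y/\delta$ blocks at $o$. It has absorbed exactly $A$ before this, with $|A|\le y\delta^{-2}$. All edges leaving $A$ have labels above $\delta$.

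For each $i$, the expected number of $x$ whose $i$-th block is entered at $o$ is one. So $\omega$ has total mass $\lesssim y$. The properties above depend only on edges touching $A$. Given them, $\pi_\delta(x)=o$ exactly when $K_\delta^A$ is infinite. Mass transport and Proposition~\ref{obstacles}(iii) give
\begin{equation}\label{source}
\int\alpha\,d\omega=q+o(1).
\end{equation}
For a plain point we take $\omega$ to be the unit mass at $A=\emptyset$. Histories that do not touch depend on disjoint sets of edges, so they are governed by the product of these measures.

\emph{Touching branches.} The points $v_i=\pi_\delta(x_i)$ have a blueprint, and only finitely many blueprints occur. The \emph{branch} of a vertex $c$ of the blueprint is the union of the ponds and histories of $c$ and its descendants. We claim that tuples in which two sibling branches touch are negligible. Apply Lemma~\ref{degenerate} at level $\delta$, with the histories as obstacles, and suppose that (D1) fails.

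If a pond of one branch touches a pond of the other, consider the tree path between the two adjacent vertices. It contains the outlets of both branches. So (D7) holds if its length is at least $\ell_1$, and (D8) holds otherwise. If a pond of one branch touches the history of a source $x_i$ of the other, consider the tree path from $v_i$ to the touching vertex. It contains the outlet of the first branch. So (D2) holds if its length is at least $\ell_1$, and (D4) holds otherwise. This proves the claim, and we discard these tuples.

\emph{Induction from the leaves.} For a pond $c$ of the blueprint, let $\omega_c$ be the expected number of realizations of its branch $A$ whose outlet leads to $o$, with a factor $\theta(\delta)$ for each source. In this count we drop the requirement that $o$ be connected to infinity. So each pond is only required to be a cluster for the labels below that of its outlet, and $o\notin A$. We regard $\omega_c$ as a measure on $A$ together with its levels, sizes and distances.

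A realization depends only on edges touching $A$, and the edges leaving $A$ have labels at least the level of $c$. So if the children of $c$ have branches $v_1A_1,\dots,v_jA_j$, then at any lower level $\eps u$ the pond $c$ is the cluster $K^v$ in fresh labels. Each possible outlet opens with intensity $\eps\,du$. Thus $\omega_c$ is obtained from the measures of the children by the sum in Proposition~\ref{obstacles}. Weighting $\omega_c$ by $\alpha(A)$ produces exactly the weight in part (ii).

By Propositions~\ref{obstacles} and~\ref{clusters}, the measure $\alpha\,\omega_c$ is therefore asymptotic to the product of the measures $\alpha\,\omega$ of the children and of
\[
\eps\kappa_\eps\beta m^j\,du\,\bN_u(dT)\,\mu_T^{\otimes j}(dv),\qquad\text{where }\eps\kappa_\eps\beta m^j\sim m^{j-1}.
\]
The errors are uniform in the obstacles. They can be integrated because, by the same induction, $\omega_c$ has total mass $O(m^{k_c-1})$, where $k_c$ is the number of leaves descending from $c$. The cutoffs on sizes and levels are almost everywhere continuous for the limit.

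A realization of the whole blueprint consists of true ponds, with its last outlet leading into $\cC_{\eps s}$, exactly when $K_{\eps s}^A$ is infinite. This has probability $\alpha(A)\theta(\eps s)+o(\eps)$. The powers of $m$ multiply to $m^k$, and $\theta(\eps s)/\theta(\delta)\to s/t$. By mass transport, \eqref{source} and Lemma~\ref{formula}, we obtain the result.
\end{proof}

\begin{corollary}\label{GP}
Under $\P^\delta$, the space $\Scale(1/h,1/m;\Gamma(o)\cap\cC_\delta)$, rooted at $o$, converges in distribution to $\cM_{s,t}$ in the Gromov--Prokhorov topology.
\end{corollary}

\begin{proof}
Take all points plain. By (M2) and the method of moments \cite{FR}, the regular part of the cell converges, on the event that $o$ is regular. The case $k=0$ shows that $\lim_\eps\P^\delta(o\text{ is regular})$ increases to $1-s/t$ as $L\to\infty$. This is also the limit of $\P^\delta(o\notin\cC_{\eps s})$. By mass transport, the expected fraction of irregular points in $\Gamma(o)\cap\cC_\delta$ is therefore small for large $L$.
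\end{proof}

\subsection{Convergence of the mass measure}

For a function $Z$ of a cell at level $\eps s$, put
\[
\langle Z\rangle=\theta(\delta)^{-1}\,\E\big[Z(\Gamma(o))/|\Gamma(o)|;\ o\notin\cC_{\eps s}\big].
\]
Let $X=\theta(\delta)|\Gamma|$ and $Y=|\Gamma\cap\cC_\delta|$. Then $\langle XZ\rangle$ and $\langle YZ\rangle$ are the expectations of $Z(\Gamma(o))\mathbf 1_{\{o\notin\cC_{\eps s}\}}$ under $\P$ and under $\P^\delta$ respectively.

\begin{proposition}\label{mass}
For fixed $s$, we have $\lim_{t\to\infty}\limsup_{\eps\to0}\langle|X-Y|\rangle=0$.
\end{proposition}

\begin{proof}
Let $Y'$ be the number of regular points of the cell. Let $X'$ be $\theta(\delta)$ times the number of its admissible points $x$ with $\pi_\delta(x)$ regular. Define $X''$ in the same way, with the further condition $\Delta_\delta(x)\le Q\delta^{-3}$. By Proposition~\ref{volume}, $\langle X'-X''\rangle\le\eta_Q$ for small $\delta$, where $\eta_Q\to0$ as $Q\to\infty$.

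Put $b=tm$. Proposition~\ref{tuples} and (M2) give
\[
\langle X'Y'\rangle=q\langle Y'^2\rangle+o(b),\qquad \langle X'Y'^2\rangle\le Cb^2+o(b^2),
\]
where $C$ does not depend on $t$, $L$ or $y$.

The pairs of sources counted by $\langle X''^2\rangle$ are of three kinds.
\begin{itemize}
\item Pairs whose entry points in $\cC_\delta$ are within distance $1/\delta$. They contribute at most $\theta(\delta)Q\delta^{-3}\lesssim Qb/t^3$.
\item Pairs whose histories do not touch. They contribute at most $q^2\langle Y'^2\rangle+o(b)$, by Proposition~\ref{tuples}.
\item Pairs whose histories are disjoint but touch, and whose entry points are joined, off both histories, by a $\delta$-open path of length between $1/\delta$ and $R^2/\eps$.
\end{itemize}
For the third kind, note that two invasions are independent until they touch. By mass transport, the expected number of $x$ whose first $V$ invaded vertices touch the first $V$ of $o$ is therefore $\lesssim V^2$. We take $V=y\delta^{-2}$. There are $(y/\delta)^2$ choices for the indices of the two entry blocks. Given the histories, the connecting path has probability at most $\eps^{4-o(1)}$, by thinning and \eqref{long}. So these pairs contribute at most $\theta(\delta)\eps^{-2-o(1)}=o(b)$.

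By Cauchy--Schwarz, $\langle(X'-X'')Y'\rangle\lesssim b\,\eta_Q^{1/2}$. Expanding the square gives
\[
\limsup_{\eps\to0}\;b^{-1}\langle(X''-qY')^2\rangle\lesssim Q/t^3+\eta_Q^{1/2}.
\]
For $\zeta>0$ we have $\langle\mathbf 1_{\{Y'\ge\zeta b\}}\rangle\le1/(\zeta b)$. Since $X\ge X''$, another application of Cauchy--Schwarz gives
\[
\langle(Y-X)_+\rangle\le\langle Y-Y'\rangle+(1-q)+\langle Y'\mathbf 1_{\{Y'<\zeta b\}}\rangle+C\zeta^{-1/2}\big(Q/t^3+\eta_Q^{1/2}\big)^{1/2}+o(1).
\]
By Corollary~\ref{GP} and its proof, the third term is at most $\P(W_{s,t}\le\zeta t)$ in the limit $\eps\to0$, $L\to\infty$.

Choose $\zeta$ small using (M2). Then choose $y$ large using Proposition~\ref{invasion}(i), then $Q$, then $t$, and finally $L$. Every term is then small. Since $\langle X\rangle-\langle Y\rangle\to s/t$, the result follows.
\end{proof}

\subsection{Tightness}

\begin{lemma}\label{tight}
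Fix $s$ and $\eta>0$.
\begin{enumerate}
\item $\displaystyle\lim_{s'\to\infty}\limsup_{\eps\to0}\P\big(\exists x\in\Gamma_{\eps s}(o):d(x,\pi_{\eps s'}(x))>\eta h\big)=0$.
\item The convergence in Corollary~\ref{GP} holds in the GHP topology.
\end{enumerate}
\end{lemma}

\begin{proof}
For an equivariant set $Z$, mass transport gives
\begin{equation}\label{transfer}
\begin{aligned}
\P\big(\Gamma(o)\cap Z\ne\emptyset,\ |\Gamma(o)|\le n\big)&\le n\,\P(o\in Z),\\
\P^\delta\big(\Gamma(o)\cap Z\ne\emptyset,\ |\Gamma(o)\cap\cC_\delta|\le n\big)&\le n\,\P(o\in Z)/\theta(\delta).
\end{aligned}
\end{equation}
Note also that a block meeting a cell is contained in it.

(i) Let $\delta_i=2^i\eps s'$ and $\lambda_i=(2^is')^{1/20}$, for $i\geq0$ up to the last index $I$ with $\delta_I\le\eps^{0.4}$. Let $Z$ be the union of the sets $Z(\delta_i,\lambda_i)$ and of $\{x:V_{\delta_I}(x)>\eps^{-0.9}\}$. By Lemma~\ref{clean} and Proposition~\ref{invasion}(i), $\limsup_\eps\eps^{-3}\P(o\in Z)\to0$ as $s'\to\infty$. By \eqref{transfer} and Proposition~\ref{volume}, the cell avoids $Z$ with high probability. Lemma~\ref{clean}(ii) then gives, for every $x$ in the cell,
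\[
d(x,\pi_{\eps s'}(x))\lesssim\eps^{-0.9}+\sum_i\lambda_i^{11}/\delta_i\lesssim\eps^{-0.9}+(s')^{-9/20}\eps^{-1}.
\]

(ii) Take $M>t$ large. By the second bound in \eqref{transfer} and Corollary~\ref{GP}, the cell avoids $Z(M\eps,M^{1/2})$ with high $\P^\delta$-probability. On this event, apply Lemma~\ref{clean}(i) to the paths of $\Gamma(o)\cap\cC_\delta$. Each ball of radius $2M^{-1/2}/\eps$ in this tree either contains at least $M^{-5/2}\eps^{-2}$ vertices or is the whole tree. The total mass converges, and its limit is positive unless the space is trivial. So, for each radius, the smallest rescaled mass of a ball is tight away from zero. This lower mass bound upgrades Gromov--Prokhorov convergence to GHP convergence \cite[Section~6]{ALW}.
\end{proof}

\subsection{Convergence to $\cM^\infty$}

\begin{proof}[Proof of Theorem~\ref{main}]
Fix $s$. Take $s'\gg s$, then $t\gg s'$, and put $\delta=\eps t$. Call the cells at level $\eps s'$ \emph{subcells}. We use $\langle\cdot\rangle$, $X$ and $Y$ for subcells. Add to $\Gamma=\Gamma_{\eps s}(o)$ the vertex $\pi_{\eps s}(o)$, with zero mass, and divide distances by $h$.

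Consider two measures on $\Gamma$. The measure $\mu_X$ gives mass $\theta(\delta)/(tm)\sim2\beta/m$ to each vertex. The measure $\mu_Y$ gives mass $1/(tm)$ to each vertex of $\cC_\delta$.

By Lemma~\ref{tight}(i), with high probability all subcells of $\Gamma$ have small diameter and $\Gamma\cap\cC_\delta$ is almost dense in $\Gamma$. By mass transport,
\[
\E\Bigg[\frac{\sum_{S}|\mu_X(S)-\mu_Y(S)|+(\mu_X+\mu_Y)(\Gamma\cap\cC_{\eps s'})}{\mu_X(\Gamma)};\ o\notin\cC_{\eps s}\Bigg]\le\langle|X-Y|\rangle+\frac{s'}t+o(1),
\]
where $S$ runs over the subcells of $\Gamma$. The right side is small by Proposition~\ref{mass}, and $\mu_X(\Gamma)$ is tight by Proposition~\ref{volume}. So $(\Gamma,\mu_X,o)$ is close in the GHP distance, with high probability, to
\[
\mathcal X=\big(\Gamma\cap\cC_\delta,\ \mu_Y,\ \pi_{\eps s'}(o)\big).
\]

The space $\mathcal X$ and the subcell of $o$ do not change when $o$ moves within its subcell. Hence their joint laws under $\P$ and under $\P^\delta$ differ in total variation by at most $\langle|X-Y|\rangle+s'/t+o(1)$. In particular, under $\P^\delta$ too, $\pi_{\eps s'}(o)$ is close to $o$ with high probability. By Lemma~\ref{tight}(ii), the law of $\mathcal X$ is then close to that of $\Scale(1,1/t;\cM_{s,t})$. By (M1), the latter is close to the law of $\cM_s$. We have proved that
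\[
\Scale\big(1/h,\,2\beta/m;\ \Gamma_{\eps s}(o)\big)\to\cM_s
\]
in distribution, in the GHP topology.

Finally, fix a radius $\varrho$. By Lemma~\ref{descent}, the probability that $d(o,\pi_{\eps s}(o))\le\varrho h$ tends to zero as $s\to0$, uniformly in small $\eps$. Outside this event, the balls of radius $\varrho h$ about $o$ in $\mathsf T$ and in the cell coincide. With (M1), this gives local GHP convergence.
\end{proof}

\appendix

\section{Proofs of the a priori estimates}\label{app:A}

\subsection{Long paths}

\begin{proof}[Proof of Lemma~\ref{paths}]
Let $\phi(\ell)=\P(\len K_0\ge\ell)$. Cut a path of length $\ell$ at each of its vertices between positions $\ell/4$ and $\ell/2$. By BK and \eqref{long},
\begin{equation}\label{subarm}
\P(\len K_{-a}\ge\ell)\lesssim(a\ell)^{-1}e^{-ca\ell}\phi(\ell/2).
\end{equation}
Let $p$ and $p_-$ be the edge probabilities at levels $u$ and $-a$. Put
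\[
z^2=\frac{p^2}{p_-}+\frac{(1-p)^2}{1-p_-}=1+O(a^2),\qquad p_+=\frac{p^2}{p_-z^2}=p_c+O(a).
\]
The probability of a given cluster under $p$ is the geometric mean of its probabilities under $p_-$ and $p_+$, times $z$ to the power of the number of edges touching it. Under $p_+$, a path of length $1/a$ has probability $\lesssim\phi(1/a)$, by thinning. So Cauchy--Schwarz and \eqref{subarm} give, on any subgraph and for $\ell\ge2/a$,
\[
\P(|K_u|\le n,\ \len K_u\ge\ell)\lesssim e^{Ca^2n-ca\ell}\phi(1/a).
\]
Take $u=0$, $a=M/\ell$ and $n=a^{-2}$. With \eqref{basic} we get $\phi(\ell)\le CM/\ell+Ce^{-cM}\phi(\ell/M)$. For a large fixed $M$, induction as in \cite{KN} gives $\phi(\ell)\lesssim1/\ell$. All three claims follow, the first by thinning.
\end{proof}

\subsection{Capacity and escape}

For a finite set $S$, let $\capa(S)$ be the maximum of $|S'|^2/\langle\mathbf 1_{S'},\tau^2\mathbf 1_{S'}\rangle$ over nonempty $S'\subset S$. Here $\langle\cdot,\cdot\rangle$ is the $\ell^2$ inner product. The capacity is increasing in $S$ and at most $|S|$. Let $K_u(S)$ be the union of the $u$-clusters meeting $S$.

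\begin{lemma}\label{capacity}
We have $\capa(S)\gtrsim|S|^{3/5}$. For $a,u>0$,
\[
\E|K_{-a}(S)|\ge\chi(a)\capa(S),\qquad \P(S\cap\cC_u=\emptyset)\le e^{-u\capa(S)}.
\]
\end{lemma}

\begin{proof}
H\"older's inequality for the spectral measure, applied below criticality and passed to the limit, gives
\[
\langle\mathbf 1_S,\tau^2\mathbf 1_S\rangle\le|S|^{3/5}\langle\mathbf 1_S,\tau^5\mathbf 1_S\rangle^{2/5}\lesssim|S|^{7/5}.
\]
Next let $Z_x=|K_{-a}(x)\cap S'|$. Then $\sum_x\E Z_x=\chi(a)|S'|$, and $\sum_x\E Z_x^2\le\chi(a)\langle\mathbf 1_{S'},\tau^2\mathbf 1_{S'}\rangle$ by BK. Cauchy--Schwarz gives the second claim.

For finite $W\supset S$, let $\varphi_u(W)$ be the sum, over the edges leaving $W$, of the probability that the inner endpoint is $u$-connected to $S$ inside $W$. By BK, $\E|K_{-a}(S)|\le|W|+\varphi_0(W)\chi(a)$. Letting $a\to0$ gives $\varphi_u(W)\ge\varphi_0(W)\ge\capa(S)$ for $u\ge0$.

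Now take a finite $\Lambda\supset S$, and let $\mathcal W$ be the set of vertices not $u$-connected to $\Lambda^c$. As in \cite{DT}, Russo's formula and conditioning on $\mathcal W$ give
\[
-\frac{d}{du}\P(S\subset\mathcal W)=\E[\varphi_u(\mathcal W);S\subset\mathcal W]\ge\capa(S)\,\P(S\subset\mathcal W).
\]
Integrate, and let $\Lambda$ exhaust $G$.
\end{proof}

A \emph{block exploration} of $G\setminus A$ reveals distinct $\delta$-blocks $B_1,B_2,\dots$ of this graph, with the labels of all edges touching them. The starting vertex of each block, and the decision to stop, depend only on what has been revealed. Given the past, each block is dominated by a fresh $\delta$-block of its starting vertex.

\begin{lemma}\label{escape}
Fix $c_0>0$. Let $y\ge1$ and $|A|\le y^{1/10}\delta^{-2}$, and consider a block exploration with at most $y/\delta$ blocks. The probability that their total size is at least $c_0y\delta^{-2}$, while none meets an infinite $\delta$-cluster of $G\setminus A$, is $\lesssim\exp(-cy^{1/5})$.
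\end{lemma}

\begin{proof}
We may assume that $y$ is large. Let $S$ be the union of the blocks.

\emph{Step 1: capacity.} We show that, outside an event of the required probability, $|S|\ge c_0y\delta^{-2}$ implies $\capa(S)\ge b:=cy^{1/5}\delta^{-2}$. If $y\ge\delta^{-2}$, or if $\delta$ is bounded below, this follows from $\capa(S)\gtrsim|S|^{3/5}$.

Otherwise put $y_0=\min(y,\delta^{-1/2})\ge y^{1/4}$. Split the blocks into at most $2y/y_0$ groups, each of at most $y_0/\delta$ consecutive blocks. Some group has size at least $n=c_0y_0\delta^{-2}/2$. Consider any group, stopped when its size reaches $n$.

Let $B$ be one of its blocks and $S_-$ the union of the earlier ones. Call $x\in B$ \emph{bad} if $\tau^2\mathbf 1_B(x)>\Lambda$ or $\tau^2\mathbf 1_{S_-}(x)>1$, where $\Lambda$ is a large constant. Treat separately the vertices within open distance $\ell=\delta^{-0.9}$ of the starting vertex. By BK, \eqref{ball} and \eqref{long}, the conditional mean of the number $N$ of bad vertices in $B$ is at most
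\[
\Lambda^{-1}\chi(\delta)\tau^4(o,o)+C\ell+Cn\ell^{-2}\le\frac{c_0}{16\delta}
\]
for small $\delta$, since $n\lesssim\delta^{-5/2}$. As $N\le|B|$, the moment bounds in \eqref{basic} give, for small $\xi>0$,
\[
\E\big[e^{\xi\delta^2N}\mid\text{past}\big]\le1+\delta\,(c_0\xi/16+C\xi^2).
\]
So the group has fewer than $n/2$ bad vertices, except with probability $e^{-cy_0}$. The set $S'$ of its other vertices satisfies $\langle\mathbf 1_{S'},\tau^2\mathbf 1_{S'}\rangle\le(\Lambda+2)|S'|$. If the group reaches size $n$, its capacity is therefore $\gtrsim n$. A union bound over the groups completes the step.

\emph{Step 2: sprinkling.} Continue the exploration through all $\delta$-open edges, and let $S^+$ be the resulting set. We must bound the probability of the event $\mathcal F$ that $S^+$ is finite and $\capa(S)\ge b$.

Condition on the exploration, on $\mathcal F$. The labels off $S^+\cup A$ are fresh. Let $\Psi$ be the number of edges from $S^+\cup A$ to vertices that are $\delta/2$-connected to infinity off this set. With $p$ the edge probability at level $\delta/2$, Lemma~\ref{capacity} gives $\E(1-p)^\Psi\le e^{-\delta b/2}$. So $\Psi\ge c\delta b$ with probability at least $3/4$. The edges starting in $A$ contribute a mean $\lesssim\delta|A|$, which is much smaller than $\delta b$. Thus, with conditional probability at least $1/2$, at least $c'\delta b$ edges join $S^+$ to the union $\cC$ of the infinite $\delta/2$-clusters of $G\setminus A$.

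Now condition on $\cC$ instead. While the exploration remains outside $\cC$, each edge to $\cC$ that it reveals is $\delta$-open with conditional probability at least $c\delta$. If one of them is, then $S^+$ is infinite. Hence $\P(\mathcal F)/2\le(1-c\delta)^{c'\delta b}$, as required.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{invasion}]
We may assume that $y$ is large. Call an edge a \emph{window edge} if its label lies in $(-\delta,2\delta]$. Each newly revealed label does so with probability at most $3\delta$. So there is $c_0>0$ such that, except with probability $e^{-cy/\delta}$,
\begin{equation}\label{window}
\text{fewer than } y/(5\delta)\text{ window edges touch the first }2c_0y\delta^{-2}\text{ explored vertices.}
\end{equation}

(i) Invasion is a block exploration. Suppose that $J_\delta>y/\delta$ and $J_{2\delta}\le3y/(4\delta)$. At most $J_{2\delta}$ of the $\delta$-blocks are entered up to the time of entering $\cC_{2\delta}$. All later ones are entered by window edges. By \eqref{window}, the first $\lfloor y/\delta\rfloor$ blocks then have total size at least $c_0y\delta^{-2}$, and none of them is in $\cC_\delta$. Writing $\psi(\delta,y)=\P(J_\delta>y/\delta)$, Lemma~\ref{escape} gives
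\[
\psi(\delta,y)\le\psi(2\delta,3y/2)+C\exp(-cy^{1/5}).
\]
Iterate until $\delta$ is of order $\delta_0$. There Lemma~\ref{escape} applies directly, because each block has at least one vertex. For $V_\delta$, apply Lemma~\ref{escape} to the invasion stopped when it reaches size $y\delta^{-2}$ or $\lfloor y/\delta\rfloor$ blocks.

(ii) On $\{o\in\cC_{2\delta}\}$, every block after $B$ is entered by a window edge. The bound \eqref{window} remains valid given $B$. Apply Lemma~\ref{escape} with $A=B$, conditionally on the labels touching $B$.

(iii) If $u\le M^{-1/4}\eps$, use \eqref{basic}. Otherwise put $\delta=u$ and $y=M^{1/2}$. Then $|A|\le L^3\delta^{-2}$, and it suffices to show that $\delta^{-1}\P(y\delta^{-2}\le|K^A_\delta|<\infty)\to0$ as $y\to\infty$.

Explore $K_\delta^A$ block by block, and let $A'$ be the explored set when its size first reaches $\delta^{-2}$. This happens with probability $\lesssim\delta$. The expected number of blocks explored up to then is at most $1+C\delta\,\E(|K_\delta|\wedge\delta^{-2})\lesssim1$. By Markov's inequality for the squared block sizes, $|A\cup A'|>y^{1/10}\delta^{-2}$ has probability $\lesssim\delta y^{-1/5}$. If $|K_\delta^A|\ge y\delta^{-2}$ and \eqref{window} holds, then the next $y/\delta$ blocks, or all the remaining ones if there are fewer, have total size at least $c_0y\delta^{-2}$. Apply Lemma~\ref{escape} in $G\setminus(A\cup A')$, conditionally on the first stage.
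\end{proof}

\subsection{Depth and volume}

\begin{proof}[Proof of Lemma~\ref{descent}]
The vertex $\pi_\delta(o)$ is the starting vertex of an invaded block. On the event in question, it starts an infinite $\delta$-open path that avoids the earlier blocks and is $\delta/M$-open after its first $1/\delta$ edges. Cut this path at its last label above $\delta/M$, if there is one. Given the earlier blocks, its probability is at most
\[
\theta(\delta/M)\big(1+C\delta\,\E|\bB_\delta(o,1/\delta)|\big)\lesssim\delta/M .
\]
Sum over the first $M^{1/2}/\delta$ blocks and use Proposition~\ref{invasion}(i).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{volume}]
Fix a large $Q$. Consider the scales $a=2^i\delta\le\delta^{1/2}$, and put $\Lambda=\Lambda_a=Q2^{i/10}$. Call $x$ \emph{good} if, at each of these scales,
\[
J_a(x)\le\Lambda/a,\qquad V_a(x)\le\Lambda a^{-2},\qquad d(\pi_{\Lambda a}(x),\pi_{2a}(x))>1/(\Lambda a).
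\]
By Proposition~\ref{invasion} and Lemma~\ref{descent}, $\P(o\text{ is not good})\lesssim Q^{-1/2}$. By mass transport, the same bound holds for the expected fraction of such points in the cell. So it suffices to show that the expected number of good $x\in\Gamma_\delta(o)$, on the event that $o$ is good, is $\lesssim Q^8\delta^{-3}$.

Let $z\notin\cC_\delta$ be the vertex where the futures of $o$ and $x$ merge. As in the proof of Proposition~\ref{mass}, the expected number of $x$ whose first $V$ invaded vertices touch the first $V$ of $o$ is $\lesssim V^2$. If $z\notin\cC_a$ for the largest scale $a$, this gives a contribution $\lesssim Q^2\delta^{-2.1}$.

Otherwise $z\in\cC_{2a}\setminus\cC_a$ for some scale $a$. Put $\ell=\lfloor1/(\Lambda a)\rfloor$. Since $o$ is good, the last $\ell$ edges of its future before $z$ are $(1/\ell)$-open. Let $w$ be the vertex where they begin. Let $v$ be the vertex at which $o$ enters the $a$-block of $w$, and $v'$ the vertex at which $x$ enters the $a$-block of $z$.

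The two invasions, stopped just before $v$ and $v'$, are disjoint from each other and from the tree path between $v$ and $v'$. This path has length at least $\ell$. It is $(-a)$-open, apart from a segment of length $\ell$ that is $(1/\ell)$-open. Let $g(v,v')$ be the probability that such a path exists.

Cut the path at its first and last labels above $-a$. This removes $j\in\{0,1,2\}$ edges, each of probability $\lesssim1/\ell$. If $j=2$, the middle piece has length at most $\ell$ and can be thinned. One of the $j+1$ pieces has length $\gtrsim\ell$. So \eqref{ball} and \eqref{long} give
\[
\sup g\lesssim\sum_{j=0}^2\ell^{-j}\ell^{\,j-4}\lesssim\ell^{-4},\qquad
\sum_{v'}g(v,v')\lesssim\chi(a)+\chi(a)^2/\ell\lesssim\Lambda/a .
\]

There are $(\Lambda/a)^2$ choices for the indices of the two blocks. If the stopped invasions do not touch, they are governed by the product law. Summing over $x$ then sums over $v'$, and the contribution is $\lesssim(\Lambda/a)^3$. If they touch, the contribution is $\lesssim(\Lambda/a)^2(\Lambda a^{-2})^2\ell^{-4}\lesssim\Lambda^8a^{-2}$. The sum over scales is $\lesssim Q^8\delta^{-3}$.

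Finally, if $d(\pi_\delta(o),\pi_{\delta/M}(o))>1/\delta$, then $\Delta_\delta(o)\le|\Gamma_{\delta/M}(o)|$. So Lemma~\ref{descent} gives the second claim.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{clean}]
Fix a small constant $\eta$. Call a $\delta$-block \emph{long} if it contains an open path of length $\eta/\delta$. The set $Z$ has three parts.

\emph{First part.} Suppose that a $2\delta$-open path of length $\lambda/\delta$ meets no long block. Then its window edges are less than $\eta/\delta$ apart. So it contains $j+1$ successive window edges, with $j=\lfloor\lambda/2\rfloor$, preceded and followed by subpaths of length $1/\delta$. Put in $Z$ the initial vertex of the first window edge of every such pattern. By BK, \eqref{ball} and Lemma~\ref{paths}, these vertices have density $\lesssim\delta^3(C\eta)^j$. We choose $\eta$ so that $C\eta\le1/2$.

\emph{Second part.} Put in $Z$ one uniformly chosen vertex of each long block that has size outside $[\delta^{-2}/\lambda,\lambda\delta^{-2}]$ or contains an open path of length $\lambda/\delta$. By Lemma~\ref{paths} with $a=n^{-1/2}$, and by \eqref{basic}, long blocks of size in $[n,2n]$ have density $\lesssim n^{-3/2}\exp(-c/(\delta\sqrt n))$ for $n\le\delta^{-2}$. By \eqref{basic}, blocks larger than $\lambda\delta^{-2}$ have density $\lesssim\delta^3e^{-c\lambda}$. By Lemma~\ref{paths}, blocks larger than $\delta^{-2}/\lambda$ with a path of length $\lambda/\delta$ have density $\lesssim\lambda\delta^3e^{-c\lambda}$. So this part has the required density, and all long blocks together have density $\lesssim\delta^3$. Claim (i) follows.

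\emph{Third part.} Let $y=\lambda^{10}$. Put in $Z$ one vertex of each remaining long block $B\subset\cC_{2\delta}$ whose invasion either has $J_\delta>y/\delta$ or meets more than $Cy$ long blocks among its first $y/\delta$. Each new block is long with conditional probability $\lesssim\delta$. With Proposition~\ref{invasion}(ii), this gives the required density.

A path $\gamma$ as in (ii) therefore meets $O(y)$ long blocks. It spends at most $\lambda/\delta$ steps in each of them, and at most $\lambda/\delta$ steps in each stretch before, between or after them. This proves (ii).
\end{proof}

\section{Proofs of the results on obstacles}\label{app:B}

\subsection{Degenerate tuples}

\begin{proof}[Proof of Lemma~\ref{degenerate}]
Thinning a bounded number of paths of length at most $r$ to level $-\eps$ costs $\eps^{-o(1)}$, and we omit such factors. By \eqref{ball} with large $k$, we may assume that $|\bB_u(o,3r)|\le\eps^{-2-\gamma}$, for any fixed $\gamma>0$. Re-root at $v_i$. It then suffices to show, for some $c>0$, that a condition on $v_i$ alone has probability $O(\eps^{1+c})$, and that the expected number of $v_{i'}$ meeting a condition on the pair is $O(\eps^{-1+c})$.

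The following bounds come from BK, \eqref{basic}--\eqref{long} and Lemma~\ref{paths}.
\begin{center}
\begin{tabular}{ll@{\qquad}ll}
\toprule
\multicolumn{2}{l}{Probability} & \multicolumn{2}{l}{Expected number of $v_{i'}$}\\
\midrule
(D2) & $\eps^{-2}\ell_1^{-4}=\eps^{1.2}$ & (D1) & $\ell_3=\eps^{-0.99}$\\
(D3) & $\ell_1/(\ell_2\ell_3)=\eps^{1.09}$ & (D6), touching & $\eps^{-4}\ell_3^{-4}=\eps^{-0.04}$\\
(D4) & $\ell_2a_0/\ell_3=\eps^{1.01}$ & (D6), sum & $\eps^{-1/2}(\eps^{-2}\ell_3^{-3}+a_0\eps^{-1})\lesssim\eps^{-0.58}$\\
(D5) & $\exp(-c\eps^{-0.01})$ & (D8) & $\eps^{-1}\cdot\eps\cdot\ell_1\cdot\eps\cdot\eps^{-1}=\eps^{-0.8}$\\
(D7) & $\eps^{-2-\gamma}\ell_1^{-4}=\eps^{1.2-\gamma}$ & &\\
\bottomrule
\end{tabular}
\end{center}
For (D7) we used mass transport. For (D6) we assumed that (D1) fails and applied Markov's inequality to the sum. The term $a_0\eps^{-1}$ arises as follows. A path from $v_i$ to a vertex $z$ outside its $a_0$-block has a label in $(-a_0,u]$, and a point where the path to $v_{i'}$ branches off. Cutting at both places and multiplying by $\tau(v_i,z)$ gives $a_0\tau^4(o,o)\chi(\eps)$.
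\end{proof}

\subsection{A law of large numbers in blocks}

Let $H(x)\in[0,1]$ be any equivariant function of the $a_0$-block of $x$, viewed as an open subgraph rooted at $x$. It may depend on $\eps$. Write $H(B)$ for its average over a block $B$, and $B_a$ for the $a$-block of $o$.

\begin{lemma}\label{averages}
There are $a\in[\eps^{0.95},\eps^{0.93}]$ and $c_H\in[0,1]$, depending on $H$ and $\eps$, such that
\[
\E\big[|H(B_a)-c_H|;\ |K_u|\ge m/L\big]=o(\eps),
\]
uniformly in $H$ and in $|u|\le L\eps$.
\end{lemma}

\begin{proof}
\emph{Adjacent blocks.} Put $a_1=\eps^{0.96}$. Consider $\sum_B|B|H(B)^2$, summed over the $a$-blocks in $K_{-a_1}$. When two blocks $B,B'$ merge as $a$ decreases, this sum drops by
\[
\frac{|B||B'|}{|B|+|B'|}\big(H(B)-H(B')\big)^2 .
\]
The expected total drop is at most $\chi(a_1)$. By mass transport, we may instead count only the drops at edges incident to $o$, each weighted by the size of its $a_1$-block.

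Given two $a$-blocks $B$ and $B'$, each edge leaving their union is $(-a_1)$-open with probability at least $ca$. By Lemma~\ref{capacity}, the weight therefore has conditional mean at least $ca\chi(a_1)\capa(B)$. Writing $B=B_a$, and $B'$ for the $a$-block of $z$, we obtain
\[
\int_{\eps^{0.95}}^{\eps^{0.93}}a\sum_{z\sim o}\E\Big[\big(H(B)-H(B')\big)^2\,(|B|\wedge|B'|)\capa(B)\Big]\,da\lesssim1 .
\]
Choose $a$ for which the integrand is $\lesssim1/(a\log(1/\eps))$. Then, for every fixed $\eta>0$ and $z\sim o$,
\begin{equation}\label{agree}
\P\big(\capa(B)\ge\eta a^{-2},\ |B'|\ge\eta a^{-2},\ |H(B)-H(B')|\ge\eta\big)=o(a^2).
\end{equation}

\emph{Blocks at a fixed distance.} We extend \eqref{agree} to any fixed $z$. Fix a path from $o$ to $z$. Discard the event that it meets a third block of size at least $1/a$. Together with $B$ and $B'$ being large and distinct, this has probability $\lesssim a^{5/2}$. Discard also the event that the path meets an $a_0$-block larger than $\eps^{0.01}a^{-2}$, whose probability is smaller than any power of $\eps$.

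Consider the part of the path from its last visit to $B$ to its next visit to $B'$. Resample the labels of its edges, except the last one, so that they are below $-\delta_0$. This costs a constant factor. It makes $B$ adjacent to $B'$ without merging them. It adds $o(a^{-2})$ vertices to $B$ and changes $H$ at $o(a^{-2})$ vertices. So \eqref{agree} for neighbours, with $\eta/2$, implies \eqref{agree} for $z$.

\emph{Independent blocks.} The joint law of $B$ and $B'$ agrees with the product law on pairs that do not touch. Under the product law, BK gives
\[
\E\big[|B||B'|;\ B\text{ touches }B'\big]\lesssim\chi(a)^2\,\tau^4(o,z).
\]
Also $\tau^4(o,z)\to0$ as $z\to\infty$, since $\tau^2(o,\cdot)\in\ell^2$.

Let $\hat\P$ be the law of $B$ biased by $|B|$. By \eqref{basic} and the bound $\E\langle\mathbf 1_B,\tau^2\mathbf 1_B\rangle\le\chi(a)\tau^4(o,o)$, the event
\[
\eta a^{-2}\le\capa(B)\le|B|\le a^{-2}/\eta
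\]
has $\hat\P$-probability tending to one as $\eta\to0$, uniformly in $a$. On this event the density of $\hat\P$ is $\lesssim1/(\eta a)$. Choose $\eta$ small, then $z$ far away, and let $\eps\to0$. By \eqref{agree}, two independent samples of $\hat\P$ have nearly equal averages with high probability. So, for some $c_H$,
\[
\E\big[|B_a|\,|H(B_a)-c_H|\big]=o(1/a).
\]

\emph{Conditioning on a large cluster.} Mark vertices independently with probability $\eps^2$. A cluster of size at least $m/L$ is marked with probability bounded below. Given $B_a$, a union bound over its vertices and boundary edges, with \eqref{basic}, shows that $K_u$ is marked with probability $\lesssim\eps^2|B_a|+a\eps|B_a|$. So $\P(|K_u|\ge m/L\mid B_a)\lesssim a\eps|B_a|$, and the lemma follows.
\end{proof}

\subsection{Proof of Proposition~\ref{obstacles}}

For an obstacle $A$, let $H_A(x)$ be the indicator that a $(-a_0)$-open path of length $\ell_2$ from $x$ avoids $xA$. If $A$ is empty, put $H_A=1$. Write $H_i=H_{A_i}$ and $K=K_u$.

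By Lemma~\ref{paths}, the event that $K$ has size $O(m)$ and is not short has probability $o(\eps)$. By Lemma~\ref{degenerate} we may ignore degenerate tuples. So let $v$ be a nondegenerate tuple.

\paragraph{Claim 1.} \emph{If $K^v$ is short and contains $v$, then every $H_i(v_i)=1$ and $K\setminus K^v$ contains no ghost.}

Take a path $\gamma$ in $K^v$ from $v_i$ to another point of the tuple. By (D1) it is longer than $2\ell_3$. By (D4), its first $\ell_2$ edges show that $H_i(v_i)=1$.

Suppose that $K\setminus K^v$ contains a ghost. An open path to it leaves $K^v$ for the last time by an edge into some $v_iA_i$. Join $v_i$ to the start of this edge by a path in $K^v$. By (D2), this path is shorter than $\ell_1$. At the last vertex of $\gamma$ on this path we see the configuration (D3), a contradiction. This proves the claim.

If $|K\setminus K^v|\ge\ell_2^2$, then this set contains a ghost with conditional probability at least $1/2$. So, outside negligible tuples, Claim 1 also gives $|K|=|K^v|+o(m)$.

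\paragraph{Claim 2.} \emph{If $K$ is short and contains $v$, and every $H_i(v_i)=1$, then $v\subset K^v$. The distances between the $v_i$ in $K$ and in $K^v$ differ by at most $4\eps^{-0.96}$.}

Let $\gamma$ be the path from $v_i$ to $v_{i'}$ in the MST of $K$. It avoids $v_lA_l$ for $l\ne i,i'$. Indeed, otherwise (D2) puts $\gamma$ within open distance $\ell_1$ of $v_l$, and the two halves of $\gamma$ give (D3) at $v_l$.

Let $P$ be a path witnessing $H_i(v_i)=1$. It lies in the $a_0$-block of $v_i$, which avoids the other obstacles by (D1), (D2) and (D5). Let $w$ be the last vertex of $\gamma$ on $P$. Suppose that $\gamma$ meets $v_iA_i$ after $w$. Following $P$ to $w$ and then $\gamma$ gives a path from $v_i$ to $v_iA_i$, which is shorter than $\ell_1$ by (D2). The remaining parts of $P$ and $\gamma$ then give (D3). So $\gamma$ avoids $v_iA_i$ after $w$.

Define $w'$ in the same way from the other end. The MST path between two points of a block stays in the block. So by (D5), $w$ and $w'$ are within $\eps^{-0.96}$ of $v_i$ and $v_{i'}$, in the MST of $K$ and also in that of $G\setminus A(v)$. The part of $\gamma$ from $w$ to $w'$ avoids all obstacles. Its edges remain in the MST when the obstacles are deleted. This proves the claim.

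\paragraph{Proof of (i).}
By the two claims and (D6), the left side of (i) equals, up to $o(\eps^{1-2j})$,
\[
\sum_v\E\Big[f(K,v)\prod_iH_i(v_i);\ v\subset K\Big]=\E\Big[\frac1{|K|}\sum_{v_0,\dots,v_j\in K}f(K,v)\prod_iH_i(v_i)\Big],
\]
where the equality is mass transport. Outside (D5), moving $v_i$ within its $\eps^{0.95}$-block changes $f$ by $O(\eps^{0.04})$. So we may replace each $H_i(v_i)$ in turn by its average over a block, and then by $c_{H_i}$, using Lemma~\ref{averages}.

This proves (i) with $c_{H_A}$ in place of $\alpha(A)$. Apply that statement with $j=1$, $A_0=A$, $A_1=\emptyset$ and $u=-\eps$, and let $f$ increase to $1$. The truncation error is uniformly small by \eqref{basic} and Lemma~\ref{paths}. We obtain $c_{H_A}=\alpha(A)+o(1)$.

\paragraph{Proof of (ii).}
For a nondegenerate tuple, $K^v$ contains the $a_0$-block $B$ of $o$. By \eqref{lip} and (D6), the weight differs by $O(\eps^{1/2})$ from $\sum_{z\sim o}\alpha(z^{-1}B)$. This sum has the form $D\cdot H(o)$, with $H$ as in Lemma~\ref{averages}. Repeat the proof of (i) with $H$ in place of $H_0$, and take $\kappa_\eps=Dc_H$.

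\paragraph{Proof of (iii).}
Conditions (D2)--(D5) at $o$ have total probability $o(\eps)$, so we exclude them. If $K^A_u$ is infinite, then $K$ is infinite and $H_A(o)=1$ by (D4).

Conversely, suppose that $K$ is infinite and $H_A(o)=1$. Apply the argument of Claim 2 to the first $r/2$ steps of the future of $o$. It gives an open path of length $r/4$ from $o$ that avoids $A$. By Proposition~\ref{invasion}(iii) and Lemma~\ref{paths}, the probability that $K^A_u$ is finite and has such a path is $o(\eps)$. Hence
\[
\P(|K^A_u|=\infty)=\E[H_A(o);\,|K|=\infty]+o(\eps).
\]
The event $\{|K|=\infty\}$ does not change when the root moves within a block. So mass transport and Lemma~\ref{averages} show that the right side is $c_{H_A}\theta(u)+o(\eps)$. \qed

\end{document}
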